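\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Fb}{\overline{\F}_q}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathbb{E}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\title{On the residue fields of $\Q_S$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $S$ be a finite set of prime numbers, $\Q_S$ the largest subfield of $\overline{\Q}$ unramified outside $S$ and $\infty$, and $G_S=\Gal(\Q_S/\Q)$. Fix a prime $q\notin S$ and a place of $\overline{\Q}$ above $q$. This paper concerns the property
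\[
(R_{S,q})\qquad\text{the residue field of $\Q_S$ at this place is $\Fb$.}
\]
It does not depend on the place, and it can be restated in three ways:

\smallskip
(i) the map $\widehat{\Z}\to G_S$ sending $1$ to the Frobenius element at $q$ is injective,

(ii) $\Q_S$ is dense in the maximal unramified extension of $\Q_q$,

(iii) for every $m\geq1$, some number field unramified outside $S$ has a place above $q$ whose residue degree is divisible by $m$.
\smallskip

The property is preserved when $S$ is enlarged, and it fails for $S=\emptyset$ by Minkowski's theorem. Cyclotomic fields show that the order of the Frobenius element is divisible by all powers of the primes in $S$. The difficulty lies in the other primes.

The question is one half of the problem of determining the decomposition groups of $G_S$. The introduction of \cite{CC} records the common expectation that these groups are as large as the ramification condition allows. In that paper, Chenevier and Clozel settled the ramified half when $|S|\geq2$: for $v\in S$, the map $\Gal(\overline{\Q}_v/\Q_v)\to G_S$ is injective. They used automorphic forms of all ranks with a prescribed Bernstein component at $v$. This controls the action of inertia but leaves the Frobenius eigenvalues free, so it gives no information at an unramified prime. To our knowledge, $(R_{S,q})$ was not known for any finite $S$ and any $q\notin S$. We prove it under the hypothesis of \cite{CC}.

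\begin{thm}\label{T1}
If $|S|\geq2$, then $(R_{S,q})$ holds for every prime $q\notin S$.
\end{thm}

Combined with \cite[Th\'eor\`eme A]{CC}, this determines all the decomposition groups.

\begin{cor}
If $|S|\geq2$, the decomposition group of $G_S$ at a prime $v$ is $\Gal(\overline{\Q}_v/\Q_v)$ when $v\in S$, and $\widehat{\Z}$ when $v\notin S$.
\end{cor}

\begin{cor}
Let $E$ be a number field, and $S$ a set of places of $E$ containing the archimedean places and all places above two distinct primes $p$ and $l$. The maximal extension of $E$ unramified outside $S$ has algebraically closed residue field at every place not above $S$.
\end{cor}

The second corollary follows because that extension contains $\Q_{\{p,l\}}$.

Our number fields come from cyclic covers of the projective line. Fix an odd prime $p\neq q$. The \emph{elementary} sets are the members of the smallest class of finite subsets of $\PP(\Fb)$ which contains $\{0,1,\infty\}$ and is stable under the following operations:
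\begin{itemize}
\item passing to a subset,
\item applying an element of $\PGL_2(\Fb)$,
\item replacing a set $T$ which contains $0$ and $\infty$ by $\{y: y^p\in T\}$.
\end{itemize}
This is a characteristic $q$ version of the construction by which Anderson and Ihara define higher circular units \cite{AI}. Elementary sets lift to configurations with good reduction outside $p$, and Theorem \ref{T1} is deduced from a statement over finite fields.

\begin{thm}\label{T2}
Let $p,l,q$ be distinct primes with $p$ odd, and let $m\geq1$. There are a finite field $F\subset\Fb$ and a subset $W\subset F$, of cardinality prime to $p$, such that:

(a) $W\cup\{0,1,\infty\}$ is elementary,

(b) the Frobenius of $F$ has order divisible by $m$ on the $l$-torsion of the Jacobian of the curve $C_W: y^p=\prod_{w\in W}(z-w)$.
\end{thm}

Here is the plan of the proof. If $|W|$ is large, the family of curves $C_W$ has large monodromy, and a positive proportion of all $W$ satisfy (b). We must therefore show that elementary sets are not too sparse. Let $F$ be a suitable field with $Q$ elements. If Theorem \ref{T2} fails, a sieve shows that a large elementary subset of $\PP(F)$ can be extended by at most $Q^{1-\delta}$ points (\S\ref{sieve}).

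To contradict this, we study the elementary subsets of $\PP(F)$ of maximal size. Maximality forces an exact equidistribution of $p$-th power residue symbols, and this in turn shows that such sets are large (\S\ref{conf1}). Extraction of $p$-th roots defines a Markov chain on them, and each step produces a set with a symmetry of order $p$. In the stationary state, a sample of points leaves more uncertainty about this symmetry than about the next point (\S\ref{conf2}). Roughly, a set of $N$ points is then nearly preserved by $N^{1+\eta}$ transformations of order $p$. By the product theorem in $\PSL_2$, this requires either that $N$ be close to $Q$ or that the points concentrate on a line over a proper subfield (\S\ref{symm}). The sieve excludes the first case, and equidistribution excludes the second.

\smallskip
{\it Notations:} The distinct primes $p,l,q$ are fixed, with $p$ odd. We put $F_0=\F_q(\mu_p)$, and $F_i\subset\Fb$ is its extension of degree $p^i$. Unless stated otherwise,
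\[
F=F_i,\qquad Q=|F|,\qquad L=\log Q=p^i\log|F_0|,
\]
and $i$ is large. A \emph{proper subline} of $\PP(F)$ is the image of $\PP(F')$ under an element of $\PGL_2(F)$, where $F'\subsetneq F$ is a subfield. We write $H$ for Shannon entropy, with natural logarithms, and $I$ for mutual information. If two laws on a set of $M$ elements are at total variation distance $\epsilon$, their entropies differ by at most $\epsilon\log M+\log2$.

\tableofcontents

\section{Construction of some configurations I}\label{conf1}

\subsection{Lifting to characteristic zero}
Let $R$ be the integral closure of $\Z[1/p]$ in $\Q_{\{p\}}$. The chosen place gives a reduction map $R\to\Fb$.

\begin{lemma}\label{lift}
Let $T$ be an elementary set containing $0,1,\infty$. Then $T\smallsetminus\{\infty\}$ is the reduction of a subset of $R$ which contains $0$ and $1$, and whose distinct elements differ by units.
\end{lemma}

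\begin{proof}
Call a finite set liftable if it has at most two points, or if it has the stated property after three of its points have been moved to $0,1,\infty$. A lift, together with $\infty$, is a family of disjoint sections of $\PP_R$. Any three of these sections are sent to $0,1,\infty$ by an element of $\PGL_2(R)$. So the choice of the three points does not matter, and liftable sets are stable under the first two operations.

For the third operation, we may assume that $|T|\geq3$ and, after a homothety, that $1\in T$. The nonzero elements of the lift are units, so all their $p$-th roots are units of $R$. Let $y\neq y'$ be two of these roots. If $y^p\neq y'^p$, then $y-y'$ divides the unit $y^p-y'^p$. Otherwise $y-y'=(1-\zeta)y$ with $1\neq\zeta\in\mu_p$, which is again a unit.
\end{proof}

\subsection{Maximal sets}
In this subsection $i\geq0$ is arbitrary. Let $n=n_i$ be the largest cardinality of an elementary subset of $\PP(F)$, and let $\TT=\TT_i$ be the set of those of cardinality $n$. Fix a complex character $\chi$ of $F^*$ of order $p$, and put $\chi(0)=0$. For each $x\in\PP(F)$ choose a vector $v_x\in F^2$ representing it, and put
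\[
[x,a]=\chi(\det(v_x,v_a)).
\]
For distinct points $a,b$ of a set $T$, the function $x\mapsto[x,a]/[x,b]$ divides $T\smallsetminus\{a,b\}$ into $p$ parts, which we call the \emph{$(a,b)$-classes}.

The elements $g\in\PGL_2(F)$ with $g(a)=0$ and $g(b)=\infty$ are the maps $x\mapsto\lambda\det(v_x,v_a)/\det(v_x,v_b)$, with $\lambda\in F^*$. For such a $g$ we put
\[
T^g=\{y\in\PP(F): y^p\in g(T)\}.
\]
This set is elementary if $T$ is. Besides $0$ and $\infty$, it has $p$ points above each point of the class on which $\chi\circ g=1$, and no others.

\begin{lemma}\label{equi}
Let $T\in\TT$.

(i) For $a\neq b$ in $T$, each $(a,b)$-class has $(n-2)/p$ elements, and each $T^g$ belongs to $\TT$.

(ii) A proper subline contains at most $1+\sqrt n$ points of $T$.
\end{lemma}

\begin{proof}
(i) Every class is the one on which $\chi\circ g=1$ for a suitable $\lambda$. Since $|T^g|\leq n$, every class has at most $(n-2)/p$ elements. Hence each has exactly that number.

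(ii) This is the usual spectral bound for cliques in Paley graphs. First, if $F'\subsetneq F$, then $p$ divides $(Q-1)/(|F'|-1)$. This is clear if $\mu_p\not\subset F'$. Otherwise $F'\supset F_0$, and the quotient is congruent modulo $p$ to $[F:F']$, a nontrivial power of $p$. So $\chi$ is trivial on $F'^*$.

Let $U$ be the intersection of $T$ with a proper subline. By the preceding remark, the $v_x$ can be chosen so that $[x,a]$ is constant for $x\neq a$ in $U$. By (i), the matrix $C=([x,a])_{x,a\in T}$ satisfies $C^*C=(n-1)\,\mathrm{Id}$. Its $U\times U$ block has operator norm $|U|-1$, which is therefore at most $\sqrt{n-1}$.
\end{proof}

\subsection{Growth in the tower}

\begin{lemma}\label{growth}
We have $n_{i+1}-1\geq(n_i-1)^2$. Consequently $n_i>2^{2^i}$.
\end{lemma}

\begin{proof}
Put $n=n_i$. Among the elementary sets $T\subset\PP(F_{i+1})$ such that $U=T\cap\PP(F_i)$ has $n$ points, choose one of largest cardinality. We use the symbols $[x,a]$ of the field $F_{i+1}$, whose character $\chi$ is trivial on $F_i^*$. We take $v_x\in F_i^2$ for $x\in U$.

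Let $a\neq b$ in $U$, and let $g\in\PGL_2(F_i)$ send them to $0$ and $\infty$. Form $T^g$ in $\PP(F_{i+1})$. It has $n$ points in $\PP(F_i)$, by Lemma \ref{equi} (i) applied to $U$. Hence
\[
0\geq|T^g|-|T|=\sum_{x\in T\smallsetminus\{a,b\}}\ \sum_{e=1}^{p-1}\big([x,a]/[x,b]\big)^e.
\]
Sum this inequality over the ordered pairs $(a,b)$. The points $x\in U$ contribute $(p-1)n(n-1)(n-2)$ in all. Each point $x\notin U$ contributes
\[
\sum_{e=1}^{p-1}\Big(\Big|\sum_{a\in U}[x,a]^e\Big|^2-n\Big)\geq-(p-1)n.
\]
Therefore $|T|-n\geq(n-1)(n-2)$, that is, $|T|-1\geq(n-1)^2$. The last assertion follows since $n_0\geq3$.
\end{proof}

\section{Construction of some configurations II}\label{conf2}

\subsection{A Markov chain}\label{chain}
Starting from $T\in\TT$, choose uniformly an ordered pair $a\neq b$ in $T$. Then choose uniformly an element $g\in\PGL_2(F)$ sending $(a,b)$ to $(0,\infty)$, and independently a uniform element $h\in\PGL_2(F)$. Put $T'=h(T^g)$. By Lemma \ref{equi}, this defines a Markov chain on the finite set $\TT$.

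From now on, $T$ is random with a stationary law. Thus $T$ and $T'$ have the same law, and this law is invariant under $\PGL_2(F)$.

Fix a primitive $p$-th root of unity $\zeta\in F$, and put
\[
\sigma=h\circ(y\mapsto\zeta y)\circ h^{-1}.
\]
This element has order $p$ and preserves $T'$. As $p$ is odd, $\sigma$ determines the ordered pair $(a',b')=(h(0),h(\infty))$, and conversely.

Given these data, let $y_1,y_2,\dots$ be independent uniform points of $T'$. Put $Y_k=(y_1,\dots,y_k)$ and
\[
t_k=H(y_{k+1}\mid Y_k),\qquad s_k=H(\sigma\mid Y_k).
\]
The $y_j$ are exchangeable, so $t_k$ is nonincreasing. We also have
\begin{equation}\label{basic}
\log n\leq t_k\leq\log(Q+1),\qquad s_k-s_{k+1}=I(\sigma;y_{k+1}\mid Y_k)\leq t_k.
\end{equation}

\subsection{The entropy of the symmetry}

\begin{prop}\label{lower}
For $i$ large and $1\leq k\leq\log n/(16\log p)$, we have
\[
s_k\geq t_k+\tfrac12t_{2k+1}-O(1),
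\]
with a constant independent of $i$ and $k$.
\end{prop}

\begin{proof}
By Lemma \ref{growth}, $n^{-1/4}kL$ tends to $0$. So a change of $O(n^{-1/4})$ in total variation alters the entropy of a tuple of at most $2k+2$ points by $O(1)$.

Let $\mathbf P$ be the law of $(T,a,b,X)$, where $(T,a,b)$ is as in \S\ref{chain} and $X$ consists of $k$ independent uniform points of one uniformly chosen $(a,b)$-class. We first show that
\begin{equation}\label{down}
H(\sigma,Y_k)\geq H(a,b,X)-O(1).
\end{equation}
Up to a change of $2k/n$ in total variation, we may draw the $y_j$ from $T'\smallsetminus\{a',b'\}$. The points $x_j=g^{-1}\big((h^{-1}y_j)^p\big)$ then give the law $\mathbf P$. The laws of $(a',b',Y_k)$ and of $(a,b,X)$ are invariant under $\PGL_2(F)$, which acts freely on such tuples. So each entropy is $\log|\PGL_2(F)|$ plus the entropy of the orbit. The orbit of $(a',b',Y_k)$ determines that of $(a,b,X)$, and (\ref{down}) follows.

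Next we glue two copies of $\mathbf P$. Given $T$, choose $c$ uniformly in $T$. Given $(T,c)$, choose $(a,X)$ and $(b,X')$ independently, in such a way that both $(T,a,c,X)$ and $(T,c,b,X')$ have law $\mathbf P$.

\smallskip
{\it Claim.} Given $T$, the law of $(X,X',a,b)$ is within $O(n^{-1/4})$ of the uniform law on $T^{2k+2}$.
\smallskip

For a tuple $X=(x_1,x_2,\dots)$ and a point $z\in T$ outside it, put
\[
\phi_X(z)=\big([x_j,z]/[x_1,z]\big)_{j\geq2}.
\]
Two distinct points $a,c$ outside $X$ satisfy $\phi_X(a)=\phi_X(c)$ exactly when $X$ lies in a single $(a,c)$-class. For $X\in T^k$, the triple $(a,c,X)$ then has conditional probability at least $p^{k-1}n^{-k-2}$ under $\mathbf P$.

Let $X''$ be uniform in $T^{2k}$. The map $\phi_{X''}$ has $D=p^{2k-1}\leq n^{1/8}$ possible values $v$. Let $nw_v$ be the size of its fibre over $v$. Then $\sum_vw_v\geq1-2k/n$. By Lemma \ref{equi} (i), two given distinct points lie in the same fibre with probability at most $1/D$. So $\EE\sum_vw_v^2\leq1/D+1/n$, and
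\[
\EE\sum_v(w_v-1/D)^2\leq\frac1n+\frac{4k}{Dn}\leq\frac3n.
\]
With probability at least $1-3n^{-1/4}$, we therefore have $|w_v-1/D|\leq n^{-3/8}\leq n^{-1/4}/D$ for all $v$.

Fix such an $X''=(X,X')$, and points $a,b$ outside it. The conditions $\phi_X(c)=\phi_X(a)$ and $\phi_{X'}(c)=\phi_{X'}(b)$ define a union of $p$ fibres of $\phi_{X''}$. So they hold for $(1-O(n^{-1/4}))\,np^{2-2k}$ points $c\neq a,b$. In the glued law, each such $c$ contributes at least $n\,(p^{k-1}n^{-k-2})^2$ to the probability of $(X,X',a,b)$. This probability is thus at least $(1-O(n^{-1/4}))\,n^{-2k-2}$. The bound holds for all but a proportion $O(n^{-1/4})$ of the tuples, which proves the claim.

\smallskip
Put $u=H(c\mid X,a)=H(b\mid X',c)$. The claim and the equality of the laws of $T$ and $T'$ give
\[
H(X,a)=H(Y_{k+1})+O(1),\qquad t_{2k+1}=H(b\mid X,X',a)+O(1)\leq2u+O(1).
\]
By (\ref{down}), $H(\sigma,Y_k)\geq H(Y_{k+1})+u-O(1)$. Subtracting $H(Y_k)$ gives the result.
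\end{proof}

\section{Symmetries of small subsets of the line}\label{symm}

\subsection{An incidence bound}
The next lemma is a variant of Bourgain's incidence theorem for hyperbolas over prime fields \cite{Bo}. Like that theorem, it rests on the flattening argument of Bourgain and Gamburd \cite{BG}. We use three known results.

\smallskip
(A) {\it The weighted Balog--Szemer\'edi--Gowers lemma} (\cite{BG}; see \cite{Ta} for this form). Let $\nu$ be a symmetric probability measure on a finite group, with $\|\nu*\nu\|_2\geq\|\nu\|_2/M$ and $M\geq2$. Then there are an $M^{O(1)}$-approximate subgroup $\HH$ and an element $x$ such that $|\HH|\leq M^{O(1)}\|\nu\|_2^{-2}$ and $\nu(x\HH)\geq M^{-O(1)}$. In particular $\HH$ is symmetric, contains $1$, and satisfies $|\HH^9|\leq M^{O(1)}|\HH|$.

(B) {\it Dickson's classification} \cite{Di}. A finite subgroup of $\PGL_2(\Fb)$ of order greater than $60$ either preserves a set of one or two points, or is conjugate to $\PSL_2(F')$ or $\PGL_2(F')$ for a finite field $F'$.

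(C) {\it The product theorem} (\cite{PS}, \cite{BGT}, after \cite{He}). There is an absolute $\epsilon_0>0$ such that every generating set $B$ of a simple group $\PSL_2(F')$ satisfies $B^3=\PSL_2(F')$ or $|B^3|\gg|B|^{1+\epsilon_0}$.

\begin{lemma}\label{incidence}
Let $\delta,\eta\in(0,1)$. There is a constant $C$ with the following property, for all $i\geq1$. Let $A\subset\PP(F)$ have at most $Q^{1-\delta}$ points, let $K\geq2$, and let $\Sigma$ be a set of elements of order $p$ in $\PGL_2(F)$. Assume that for each $\sigma\in\Sigma$ there is a set $B_\sigma\subset A\cap\sigma^{-1}(A)$ such that
\begin{itemize}
\item $|B_\sigma|\geq|A|/K$,
\item every proper subline contains less than half of $B_\sigma$.
\end{itemize}
Then $|\Sigma|\leq K^C|A|^{1+\eta}$.
\end{lemma}

\begin{proof}
Put $N=|A|$. Choose $\theta>0$ small in terms of $\delta$ and $\eta$, and then $\epsilon>0$ small in terms of $\theta$ and $p$. Any three points lie on a proper subline, so $|B_\sigma|\geq3$ and $|\Sigma|\leq N^6$. Taking $C=6/\epsilon$, we may assume that $K\leq N^\epsilon$. In particular $N\geq2^{1/\epsilon}$ is large. Suppose that $|\Sigma|>N^{1+\eta}$.

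Let $\mu$ be the uniform measure on $\Sigma$, and $\check\mu$ its image under inversion. Put $\nu_0=\check\mu*\mu$ and $\nu_{j+1}=\nu_j*\nu_j$. These measures act on $\ell^2(\PP(F))$, and the unit vector $f=N^{-1/2}1_A$ satisfies $\langle\mu f,f\rangle\geq1/K$. By the Cauchy--Schwarz inequality,
\[
\langle\nu_jf,f\rangle\geq K^{-2^{j+1}}\geq2N^{-\theta}\qquad\text{for }j\leq4/\theta+1.
\]
For these $j$, the set of $g$ with $|g(A)\cap A|\geq N^{1-\theta}$ has $\nu_j$-measure at least $N^{-\theta}$. It has at most $N^{3+4\theta}$ elements, since $g$ is determined by a triple of points and its image. So $\|\nu_j\|_2^2\geq N^{-3-6\theta}>N^{-4}$. As $\|\nu_0\|_2\leq1$, one of these $j$ satisfies $\|\nu_{j+1}\|_2^2\geq N^{-\theta}\|\nu_j\|_2^2$.

Apply (A) to this $\nu_j$. Since $\nu_j=\nu'*\mu$ for a probability measure $\nu'$, we obtain a set $\HH$ and an element $g$ with $\mu(g\HH)\geq N^{-O(\theta)}$. Put $\Sigma'=\Sigma\cap g\HH$. Then
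\[
N^{1+\eta/2}\leq|\Sigma'|\leq|\HH|\leq N^{3+O(\theta)},\qquad|\HH^9|\leq N^{O(\theta)}|\HH|.
\]

Let $\Gamma$ be the group generated by $\HH$. We construct a set $\Xi\subset\PP(\Fb)$ such that
\begin{enumerate}
\item $\Xi\cap\PP(F)$ is contained in a proper subline,
\item for $y\notin\Xi$, a subgroup of index at most $2$ in the stabilizer $\Gamma_y$ fixes a second point $z\neq y$.
\end{enumerate}
If $\Gamma$ preserves a set of one or two points, this set will do. Otherwise, by (B), there is a coordinate in which $\PSL_2(F')\subset\Gamma\subset\PGL_2(F')$. We take $\Xi=\PP(F')$ in this coordinate. Then (2) holds with $z=y^{|F'|}$.

To check (1) in this case, put $B=\HH^3\cap\PSL_2(F')$. By Schreier's lemma $B$ generates $\PSL_2(F')$. Also $|B|\geq|\HH|/2\geq N/2$ and $B^3\subset\HH^9$. As $\theta$ is small, (C) gives $B^3=\PSL_2(F')$. Hence $|F'|\leq N^{1+O(\theta)}<Q$. If $\Xi$ contains three points of $\PP(F)$, move them to $0,1,\infty$ by $\PGL_2(F)$. Then $\Xi\cap\PP(F)$ becomes $\PP(F\cap F')$, and $F\cap F'\neq F$. This proves (1).

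Now fix $y\in A\smallsetminus\Xi$ and $y'\in A$. By (2), the elements of $g\Gamma$ sending $y$ to $y'$ lie in at most two cosets of the torus fixing $y$ and $z$. In a suitable basis, such a coset consists of the matrices $g_1\,\mathrm{diag}(\lambda,1)$. An element of order $p$ satisfies $\mathrm{tr}^2=\tau\det$, where $\tau=(1+\xi)^2/\xi\neq0$ for some primitive $p$-th root of unity $\xi$. There are $(p-1)/2$ values of $\tau$. For each of them, the condition on $\lambda$ reads
\[
(\alpha\lambda+\beta)^2=\tau\det(g_1)\,\lambda,
\]
where $\alpha,\beta$ are the diagonal entries of $g_1$. This equation is nontrivial, so it has at most two solutions.

It follows that there are at most $2pN^2$ pairs $(\sigma,y)$ with $\sigma\in\Sigma'$ and $y\in B_\sigma\smallsetminus\Xi$. By (1), there are at least $|\Sigma'|N/(2K)$ such pairs. So $|\Sigma'|\leq4pKN<N^{1+\eta/2}$, a contradiction.
\end{proof}

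\subsection{The same bound for entropy}

\begin{prop}\label{upper}
Let $\delta,\eta\in(0,1)$. There is a constant $C$ such that the following holds for $i$ large. Let $\sigma$ be a random element of order $p$ in $\PGL_2(F)$, and $y$ a random point of $\PP(F)$. Assume that:

(a) $y$ takes at most $Q^{1-\delta}$ values,

(b) given $\sigma$, the law of $y$ is invariant under $\sigma$,

(c) given $\sigma$, each proper subline has probability at most $L^{-2}$.

\noindent Then $H(\sigma)\leq(1+\eta)H(y)+C\,\big(I(\sigma;y)+\log L\big)$.
\end{prop}

\begin{proof}
It suffices to prove this with $(1+\eta)^2$ in place of $1+\eta$. Let $\nu$ be the law of $y$, and $\nu_\sigma$ its law given $\sigma$. Let $h_\sigma$ be the entropy of $\nu_\sigma$, and $d_\sigma=\sum_y\nu_\sigma(y)\log(\nu_\sigma(y)/\nu(y))$. Then $\EE h_\sigma\leq H(y)$ and $\EE d_\sigma=I(\sigma;y)$.

Fix $\sigma$. Under $\nu_\sigma$, the function $\alpha=-\log\nu_\sigma$ has mean $h_\sigma$, and $\beta=\log^+(\nu_\sigma/\nu)$ has mean at most $d_\sigma+1$. Put $w=\lceil8(d_\sigma+1)/\eta\rceil$. By Markov's inequality and (b), the conditions
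\[
\alpha(y)\leq(1+\eta)h_\sigma,\qquad\beta(y)\leq w,\qquad\beta(\sigma y)\leq w
\]
hold together with probability at least $\eta/2-2\eta/8=\eta/4$. On this event, the integer part of $\alpha$ takes at most $3L$ values. So there is an integer $u$ with $0\leq u\leq(1+\eta)h_\sigma$ such that
\[
B_\sigma=\{y: u\leq\alpha(y)<u+1,\ \beta(y)\leq w,\ \beta(\sigma y)\leq w\}
\]
has $\nu_\sigma$-measure at least $\eta/(12L)$. Hence $|B_\sigma|\geq\eta e^u/(12L)$. By (c), a proper subline contains at most $e^{u+1}L^{-2}$ points of $B_\sigma$. This is less than half of $B_\sigma$ when $i$ is large.

By (b), both $B_\sigma$ and $\sigma(B_\sigma)$ lie in
\[
A=\{y:\nu(y)\geq e^{-u-w-1}\}.
\]
This set depends only on $(u,w)$, and it has at most $\min(e^{u+w+1},Q^{1-\delta})$ points. Lemma \ref{incidence} applies with $K=12Le^{w+1}/\eta$. It shows that the logarithm of the number of $\sigma$ with a given pair $(u,w)$ is at most $(1+\eta)u+O(w+\log L)$.

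We now regard $u$ and $w$ as functions of $\sigma$. We have $H(u)\leq\log(3L)$. Since $w$ is a positive integer, $H(w)\leq1+\EE w$. Therefore
\[
H(\sigma)\leq H(u)+H(w)+H(\sigma\mid u,w)\leq(1+\eta)\,\EE u+O(\EE w+\log L).
\]
Finally $\EE u\leq(1+\eta)H(y)$ and $\EE w=O(I(\sigma;y)+1)$.
\end{proof}

\section{Proof of the theorems}

Fix $m\geq1$. Choose an integer $d\geq\max(5,m+2)$ such that $p\nmid d+1$ and $2^{d/2}>p$. Put $\K=\F_l(\mu_p)$.

\subsection{Monodromy}\label{mono}
Let $Z\subset F$ have $d$ elements. The smooth projective curves $C_{Z\cup\{x\}}$ form a family over $U_Z=\mathbb A^1_F\smallsetminus Z$, with an action of $\mu_p\subset F$. Fix a nontrivial character of this group with values in $\K^*$. The corresponding eigenspaces of $H^1(C_{Z\cup\{x\}}\otimes\Fb,\K)$ form a lisse sheaf of rank $d$ on $U_Z$. Let $G_Z\subset\PGL_d(\K)$ be its projective monodromy group. Let $N_Z$ be the derived group of the geometric monodromy subgroup of $G_Z$.

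We use the following theorem of Wagner and Zalesskii--Serezhkin (\cite{Wa}, \cite{ZS}; see \cite[Thm. 1.1]{BM}). For $d\geq5$, let $G$ be an absolutely irreducible primitive subgroup of $\GL_d(\K)$ generated by semisimple pseudo-reflections of order at least $3$. Then, up to conjugacy in $\GL_d(\overline\K)$, the group $G$ lies between $\SL_d$ and $\GL_d$, or between $\mathrm{SU}_d$ and $\mathrm{GU}_d$, over some finite field. As recalled in \cite{BM}, this is the standard tool for finding the image of the Burau representation over a finite field.

\begin{lemma}\label{big}
(i) The sheaf is tamely ramified.

(ii) The group $N_Z$ is simple and nonabelian. The inertia group at each point of $Z$ acts nontrivially on it by conjugation.

(iii) Each coset of $N_Z$ in $G_Z$ contains an element of order divisible by $m$.
\end{lemma}

\begin{proof}
The sheaf comes from the space of configurations of $d+1$ distinct points of $\mathbb A^1$ over $\Z[\mu_p,1/pl]$. By Grothendieck's specialization theorem \cite[Exp. XIII]{SGA}, it is tame, and its geometric monodromy may be computed over $\mathbb C$. There it is the classical Jordan--Pochhammer representation (see \cite{DR}). Up to duality, generators $\gamma_1,\dots,\gamma_d$ of the inertia groups at the points of $Z$ generate the geometric monodromy group, and act on a basis by
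\[
\gamma_r(e_s)=e_s+c_{rs}e_r,\qquad
c_{rs}=\begin{cases}\xi(\xi-1)&\text{if }s<r,\\ \xi^2-1&\text{if }s=r,\\ \xi-1&\text{if }s>r.\end{cases}
\]
Here $\xi\in\K$ has order $p$. So each $\gamma_r$ is a semisimple pseudo-reflection of order $p$.

All the $c_{rs}$ are nonzero, and $\det(c_{rs})=(\xi-1)^{d-1}(\xi^{d+1}-1)\neq0$. A nonzero invariant subspace over $\overline\K$ therefore contains some $e_r$, and then all of them. So the group is absolutely irreducible. If it were imprimitive, some $\gamma_r$ would permute $p$ blocks cyclically, and $\gamma_r-1$ would have rank at least $p-1\geq2$. So it is primitive.

By the theorem just quoted, $N_Z$ is conjugate to $\PSL_d$ or $\mathrm{PSU}_d$ over a finite field. Its centralizer in $\PGL_d(\overline\K)$ is trivial, and no $\gamma_r$ is scalar. This gives (ii).

The normalizer of $N_Z$ in $\PGL_d(\overline\K)$ is the corresponding group $\PGL_d$ or $\mathrm{PGU}_d$, and it contains $G_Z$. In the unitary case we use an orthonormal basis. Each coset of $N_Z$ in the normalizer contains the class of a block matrix $\mathrm{diag}(P,\lambda,1,\dots,1)$. Here $P$ is the permutation matrix of an $m$-cycle, and the scalar $\lambda$ adjusts the determinant. As $d\geq m+2$, at least one entry $1$ occurs. So this class has order divisible by $m$.
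\end{proof}

\subsection{A sieve}\label{sieve}
We now sieve by Frobenius classes in independent covers, in the manner of Chavdarov \cite{Ch} and Kowalski \cite{Ko}. Those authors vary the coefficient prime. Here $l$ is fixed and the branch points vary.

\begin{prop}\label{few}
Assume that Theorem \ref{T2} fails for $m$. Then there is $\delta>0$ such that the following holds for $i$ large. If $Y\subset\PP(F)$ is elementary and $|Y|\geq2^{i/2}$, then $Y\cup\{x\}$ is elementary for at most $Q^{1-\delta}$ points $x\in\PP(F)$.
\end{prop}

\begin{proof}
Using $\PGL_2(F)$, we may assume that $0,1,\infty\in Y$. Put $M=|\PGL_d(\K)|$ and $r=\lfloor L/(4\log M)\rfloor$. Since $2^{d/2}>p$, for $i$ large there are $r$ distinct subsets $Z_1,\dots,Z_r$ of $Y\smallsetminus\{\infty\}$ with $d$ elements. Put $U=\bigcap_jU_{Z_j}$. Let $G$ be the image of $\pi_1(U)$ in $\prod_jG_{Z_j}$, and $G^0$ the image of the geometric fundamental group. Then $|G|\leq M^r\leq Q^{1/4}$.

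The derived group of $G^0$ is the whole of $\prod_jN_{Z_j}$. Indeed, it surjects onto each of these nonabelian simple groups, so it is enough to check that it surjects onto each product $N_Z\times N_{Z'}$ of two of them. If it did not, its image would be the graph of an isomorphism, and this graph would be normalized by $G^0$. An element of $G^0$ would then centralize $N_Z$ if and only if it centralized $N_{Z'}$. By Lemma \ref{big} (ii), this is false for the inertia at a point of $Z\smallsetminus Z'$.

The Frobenius elements of the points of $U(F)$ lie in a single coset of $G^0$. Let $\Omega$ be the set of elements of this coset which have no component of order divisible by $m$. By Lemma \ref{big} (iii),
\[
|\Omega|/|G^0|\leq(1-1/M)^r.
\]
Suppose that $x\in U(F)$ and that $Y\cup\{x\}$ is elementary. Then each set $W=Z_j\cup\{x\}$ satisfies (a) of Theorem \ref{T2}, so it fails (b). Since $H^1(C_W\otimes\Fb,\F_l)$ is dual to the $l$-torsion of the Jacobian, the Frobenius class of $x$ lies in $\Omega$.

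The geometric $G^0$-cover of $U$ is tame, with at most $dr+1$ branch points. So twice its genus is at most $|G^0|(dr+1)$. Apply Weil's bound to its twists by the elements of $\Omega$, as in the proof of Chebotarev's theorem. We find that the number of $x\in U(F)$ with Frobenius class in $\Omega$ is at most
\[
(1-1/M)^r(Q+1)+(dr+1)\,Q^{3/4}.
\]
There are at most $dr+1$ points outside $U$. The total is at most $Q^{1-\delta}$ for some $\delta>0$ depending only on $M$, once $i$ is large.
\end{proof}

\subsection{End of the proof}
Suppose that Theorem \ref{T2} fails for $m$. Take $\delta$ from Proposition \ref{few}, put $\eta=p^{-8}/4$, and return to the random variables of \S\ref{chain}. All constants below are independent of $i$. By Lemma \ref{growth} and (\ref{basic}), we have $t_k\geq2^i\log2$, whereas $\log L=O(i)$.

Let $2^{i/2}\leq k\leq2^{3i/4+1}$. For $i$ large, Proposition \ref{lower} applies in this range. With probability at least $1-k^2/n$, the entries of $Y_k$ are distinct. Condition on such a value of $Y_k$. The pair $(\sigma,y_{k+1})$ then satisfies the hypotheses of Proposition \ref{upper}:
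\begin{itemize}
\item (a) holds by Proposition \ref{few}, since $\{y_1,\dots,y_{k+1}\}\subset T'$ is elementary;
\item (b) holds since $\sigma$ preserves $T'$;
\item (c) holds by Lemma \ref{equi} (ii), since $(1+\sqrt n)/n\leq L^{-2}$.
\end{itemize}
The other values of $Y_k$ contribute $O(Lk^2/n)=O(1)$ to $s_k$. Averaging over $Y_k$, we obtain
\begin{equation}\label{up}
s_k\leq(1+\eta)t_k+O(s_k-s_{k+1}+i).
\end{equation}
In particular $s_k=O(t_k)$, by (\ref{basic}).

It remains to choose $k$. Consider the integers $j=4^e\lceil2^{i/2}\rceil$ with $0\leq e<\lfloor i/8\rfloor$. The product of the ratios $t_j/t_{4j}$ is at most $\log(Q+1)/\log n=O((p/2)^i)$. So for $i$ large, one of these $j$ satisfies $t_j\leq p^8t_{4j}$. For this $j$, choose $k$ with $j\leq k<2j$ and $s_k-s_{k+1}\leq s_j/j$. Since $2k+1\leq4j$, we have
\[
t_{2k+1}\geq p^{-8}t_k=4\eta t_k,\qquad s_k-s_{k+1}=O(t_j/j)=O(t_k/j).
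\]
Proposition \ref{lower} and (\ref{up}) now give
\[
(1+2\eta)t_k-O(1)\leq s_k\leq(1+\eta)t_k+O(t_k/j+i).
\]
This is impossible for $i$ large, because $j\geq2^{i/2}$ and $t_k\geq2^i\log2$. Theorem \ref{T2} is proved. \hfill$\square$

\medskip
We deduce Theorem \ref{T1}. Choose an odd prime $p\in S$ and another prime $l\in S$. Let $\kappa\subset\Fb$ be the residue field of $\Q_S$. Given $m$, take $F$ and $W$ from Theorem \ref{T2}. By Lemma \ref{lift}, $W$ lifts to a subset $\widetilde W$ of $R$ whose distinct elements differ by units.

The curve $C_{\widetilde W}$ is defined over a number field contained in $\Q_{\{p\}}$. It has good reduction outside $p$, and it reduces to $C_W$. The $l$-torsion points of its Jacobian are thus defined over $\Q_S$. So those of the Jacobian of $C_W$ are defined over $\kappa$. By (b), they generate an extension of $F$ of degree divisible by $m$. Hence $m$ divides the supernatural number $[\kappa F:F]$, which divides $[\kappa:\F_q]$. As $m$ is arbitrary, $\kappa=\Fb$. \hfill$\square$

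\section{The case $S=\{p\}$}

We do not know whether $(R_{\{p\},q})$ holds. The results of \S\S\ref{conf1}--\ref{symm} do not involve $l$, and the elementary sets already lift to $\Q_{\{p\}}$. The second prime is needed for the monodromy of \S\ref{mono}. For $l=p$, the geometric monodromy group of our family on the $p$-torsion is a $p$-group, and the sieve has nothing to detect.

\begin{thebibliography}{BGT}

\bibitem[AI]{AI} G. Anderson and Y. Ihara, {\it Pro-$l$ branched coverings of $\mathbf P^1$ and higher circular $l$-units}, Ann. of Math. 128 (1988), 271--293.

\bibitem[Bo]{Bo} J. Bourgain, {\it A modular Szemer\'edi--Trotter theorem for hyperbolas}, C. R. Math. Acad. Sci. Paris 350 (2012), 793--796.

\bibitem[BG]{BG} J. Bourgain and A. Gamburd, {\it Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$}, Ann. of Math. 167 (2008), 625--642.

\bibitem[BGT]{BGT} E. Breuillard, B. Green and T. Tao, {\it Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011), 774--819.

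\bibitem[BM]{BM} O. Brunat and I. Marin, {\it Image of the braid groups inside the finite Temperley--Lieb algebras}, Math. Z.; arXiv:1203.5210.

\bibitem[Ch]{Ch} N. Chavdarov, {\it The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J. 87 (1997), 151--180.

\bibitem[CC]{CC} G. Chenevier and L. Clozel, {\it Corps de nombres peu ramifi\'es et formes automorphes autoduales}, J. Amer. Math. Soc. 22 (2009), 467--519.

\bibitem[DR]{DR} M. Dettweiler and S. Reiter, {\it Middle convolution of Fuchsian systems and the construction of rigid differential systems}, J. Algebra 318 (2007), 1--24.

\bibitem[Di]{Di} L. E. Dickson, {\it Linear groups with an exposition of the Galois field theory}, Teubner, 1901.

\bibitem[He]{He} H. Helfgott, {\it Growth and generation in $\SL_2(\Z/p\Z)$}, Ann. of Math. 167 (2008), 601--623.

\bibitem[Ko]{Ko} E. Kowalski, {\it The large sieve, monodromy and zeta functions of curves}, J. reine angew. Math. 601 (2006), 29--69.

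\bibitem[PS]{PS} L. Pyber and E. Szab\'o, {\it Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016), 95--146.

\bibitem[SGA]{SGA} A. Grothendieck, {\it Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Ta]{Ta} T. Tao, {\it Expansion in finite simple groups of Lie type}, Graduate Studies in Math. 164, Amer. Math. Soc., 2015.

\bibitem[Wa]{Wa} A. Wagner, {\it Collineation groups generated by homologies of order greater than $2$}, Geom. Dedicata 7 (1978), 387--398.

\bibitem[ZS]{ZS} A. E. Zalesskii and V. N. Serezhkin, {\it Finite linear groups generated by reflections}, Math. USSR Izv. 17 (1981), 477--503.

\end{thebibliography}

\end{document}
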